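\documentclass[onecolumn,conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sI}{\mathsf{I}}

\begin{document}
\title{Second-Order Capacity and Channel Diversity for the $K$ User Interference Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $K$ user interference channel with generic coefficients has sum capacity $(K/2)\log\rho+o(\log\rho)$ at signal to noise ratio $\rho$. We determine the order of the second term, jointly in $\rho$ and in the number $L$ of frequency slots. Let $K\geq3$ and $N=(K-1)(K-2)-1$. For independent complex coefficients with bounded density and magnitudes bounded away from zero and infinity, the expected sum capacity is
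\[
\frac K2\log\rho-\Theta\left(\Big(\frac{(\log\rho)^N}{L}\Big)^{\frac1{N+1}}\right)+\cO(1),
\]
uniformly in $L$ and $\rho\geq e$. The outer bound holds for arbitrary codes of arbitrary length. We answer three questions. First, almost every constant channel falls short of $(K/2)\log\rho$ by an unbounded amount, of order $\sqrt{\log\rho}$ for three users. Second, on the order of $(\log\rho)^N$ frequency slots are necessary and sufficient for a bounded gap. With unlimited slots the capacity is therefore $(K/2)\log\rho+\cO(1)$, with no symmetry assumption on the fading law. Third, the best vector space scheme over $L$ slots achieves $K/2-\Theta(L^{-1/N})$ degrees of freedom, so that the scheme of Cadambe and Jafar converges at the optimal rate.
\end{abstract}

\section{Introduction}
The degrees of freedom of a wireless network give the leading term of its capacity at high signal to noise ratio (SNR). Cadambe and Jafar \cite{CJ} used interference alignment to show that the frequency selective $K$ user interference channel has $K/2$ degrees of freedom, meeting the outer bound of \cite{HMN}. Their theorem takes two limits, one in the SNR $\rho$ and one in the number $L$ of frequency slots. How much it says about a given network depends on how fast these limits are approached. That is the subject of this paper.

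It is now known that the limit in $L$ can be avoided. Etkin and Ordentlich \cite{EO} found constant real channels with $K/2$ degrees of freedom, and used additive combinatorics to show that nonzero rational coefficients give strictly fewer. Real interference alignment \cite{MGMK} achieves $K/2$ for almost all constant real channels, and the method extends to complex coefficients \cite{MA}. A formula in terms of information dimension appears in \cite{WSV}, and explicit sufficient conditions in \cite{SB}. These results are accurate to within $o(\log\rho)$. Approximations within a constant, outside a small set of coefficients, are available for the $X$ channel \cite{NM} and for the symmetric interference channel, in which all cross coefficients are equal \cite{OEN}. One might expect the same for a generic interference channel. On the other hand, \cite{CJ} already raised the possibility of an unbounded gap. To our knowledge this has remained undecided.

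{\bf Question 1: }\emph{How far below $(K/2)\log\rho$ is the sum capacity of a generic channel with a fixed number of frequency slots?}

With unlimited channel variation, ergodic alignment \cite{NGJV} gives a bounded gap under symmetry assumptions such as uniform phases; see also \cite[Appendix III]{JWG}. It waits for pairs of complementary channel matrices, which must match more closely as the SNR grows. This leaves open both the role of symmetry and the amount of variation that is needed.

{\bf Question 2: }\emph{Does the approximation $(K/2)\log\rho+\cO(1)$ hold without symmetry, and how many frequency slots does it require?}

The cost of limited diversity has mainly been studied for vector space schemes, which use linear precoding and zero forcing. Put
\[
N=(K-1)(K-2)-1 .
\]
Over $L$ slots the scheme of \cite{CJ} loses $\cO(L^{-1/N})$ degrees of freedom. Bresler and Tse \cite{BT} showed that this order is optimal for $K=3$. For $K\geq4$, Li and \"Ozg\"ur \cite{LO} proved a loss of order at least $L^{-1/2}$, with a stronger bound when $L$ is small in terms of $K$. Already for four users the two exponents are $1/5$ and $1/2$.

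{\bf Question 3: }\emph{How fast can vector space schemes approach $K/2$ degrees of freedom as $L$ grows?}

\subsection{Overview of Results}
Theorem \ref{thm:main} shows that the gap between $(K/2)\log\rho$ and the sum capacity has order $((\log\rho)^N/L)^{1/(N+1)}$, up to an additive constant, for all $L$ and $\rho\geq e$. The first two questions concern the two ends of this law.

The answer to Question 1 is Theorem \ref{thm:const}. For almost all coefficients the gap has order $(\log\rho)^{1-1/((K-1)(K-2))}$. The exponent is $1/2$ for three users and $5/6$ for four. A correction of order $\sqrt{\log\rho}$ appears in \cite{CJ} as a hypothetical example, and for three users it turns out to be the true one.

The answer to Question 2 is Theorem \ref{thm:gap}. The gap is bounded exactly when $L$ is at least of order $(\log\rho)^N$. In the model of \cite{CJ}, where $L$ is unlimited, this replaces $o(\log\rho)$ by $\cO(1)$ whenever the fading density is bounded.

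The answer to Question 3 is Theorem \ref{thm:lin}. The loss has order $L^{-1/N}$ for every $K\geq3$, even with arbitrarily long time extensions.

The converse rests on an entropy inequality, Lemma \ref{lem:dilate}. A signal that nearly aligns with its images under $N$ commuting maps also nearly aligns with its image under any integer polynomial in those maps. The cost is linear in the degree and in the logarithm of the coefficient norm, and does not depend on the block length. The proof adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pet}, whose analogue for dimensions is due to Lecouvey \cite{Lec}. The device of testing a minimizer of an entropy functional against its versions conditioned on sums is borrowed from \cite{GGMT}. Related results are Bukh's bound for integer dilates \cite{Bukh}, the entropic Pl\"unnecke inequalities in \cite{KM,NNZ}, and the bound $|A+\lambda A|\geq e^{c\sqrt{\log|A|}}|A|$ of Conlon and Lim \cite{CL} for finite real sets and transcendental $\lambda$, which is a combinatorial counterpart of our three user converse.

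The achievable scheme uses polynomials in the channel coefficients, as in \cite{CJ,MGMK}. We select the constellation by an extremal argument, superpose copies of it with random gains, and analyze the result by the energy method for random projections \cite{Kau}. This needs a lower bound for values of integer polynomials, Lemma \ref{lem:product}. At a single generic point such a bound is due to Amoroso \cite{Amo}; see also Mikhailov \cite{Mik}. We need it uniformly over many points and give an independent elementary proof.

\section{System Model}
There are $K\geq3$ single antenna transmitter--receiver pairs. In frequency slot $f\in\{1,\dots,L\}$ and time slot $\tau$, receiver $i$ observes
\[
Y^{[i]}(f,\tau)=\sum_{j=1}^K H^{[ij]}(f)X^{[j]}(f,\tau)+Z^{[i]}(f,\tau).
\]
The noise terms are i.i.d.\ $\mathcal{CN}(0,1)$. The coefficients are constant in time and known to all nodes. They are drawn i.i.d.\ from a bounded density on $\bC$, with magnitudes between two positive constants. Apart from the bound on the density, these are the assumptions of \cite{CJ}. The messages are independent, and the total average power is at most $\rho$ per time and frequency slot.

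Let $\sC_L(\rho)$ be the sum capacity per time and frequency slot, with no limit on the block length in time. It is a function of the coefficients. Logarithms are natural and $x^+=\max(x,0)$. For $\rho\geq e$ define
\[
S=\log\rho,\qquad \Delta_L(\rho)=\frac K2S-\sC_L(\rho),\qquad \Gamma=\Big(\frac{S^N}{L}\Big)^{\frac1{N+1}} .
\]
Note that $S/\Gamma=(LS)^{1/(N+1)}\geq S^{1/(N+1)}\geq\Gamma^{1/N}$. Unless stated otherwise, constants depend only on $K$ and on the bounds for the density and the magnitudes. The positive constants $c,C$ may change from line to line.

\subsection{The Normalized Channel}\label{sec:norm}
The links $(1,j)$ for $j\geq2$, $(i,1)$ for $i\geq2$, and $(2,3)$ form a spanning tree on the $2K$ nodes. By scaling the inputs and outputs in each slot we make these $2K-1$ coefficients equal to $1$. The scale factors are bounded above and below in magnitude. Hence $\sC_L(\rho)$ lies between the sum capacities, at powers $\rho/C$ and $C\rho$, of the unit noise channel
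\begin{equation}\label{eq:norm}
Y_i=\theta_iX_i+\sum_{j\neq i}g_{ij}X_j+Z_i,\qquad g_{1j}=g_{i1}=g_{23}=1 .
\end{equation}
There remain $N$ cross coefficients in slot $f$, which we list as $t(f)=(t_1(f),\dots,t_N(f))$. A function of $f$, such as $\theta_i$ or $t_\nu$, acts on signals as a diagonal matrix.

When working with (\ref{eq:norm}) we condition on the original coefficients of the tree. All the variables $t_\nu(f),\theta_i(f)$ are then independent, with bounded densities and with magnitudes in $[1/b,b]$ for a constant $b\geq1$. In particular there is a constant $\kappa\geq1$ such that each of them, say $z$, satisfies
\begin{equation}\label{eq:kappa}
\bE|z-\xi|^{-1}\leq\kappa\qquad\text{for all }\xi\in\bC .
\end{equation}

\subsection{Integer Polynomials in the Channel Coefficients}
Let $\cP_k$ be the set of polynomials in $\bZ[T_1,\dots,T_N]$ of total degree at most $k$ whose coefficients have absolute values summing to at most $2^k$. Write
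\[
Q(f)=Q(t(f)),\qquad v_f(Q)=-\log|Q(f)| .
\]
Almost surely $v_f(Q)$ is finite for all $Q\neq0$. We have $\cP_k\cP_l\subset\cP_{k+l}$, and a sum of at most $2^l$ members of $\cP_k$ lies in $\cP_{k+l}$. For $Q\in\cP_k$ we have $|Q(f)|\leq e^{\beta k}$, where $\beta=\log(2b)$. Counting coefficients gives
\begin{equation}\label{eq:count}
ck^{N+1}\leq\log|\cP_{k-1}|\leq\log|\cP_k|\leq Ck^{N+1}.
\end{equation}
Here and below $k$ is a positive integer. The next three lemmas are proved in Appendices \ref{app:dense} and \ref{app:product}.

\begin{lemma}\label{lem:basic}
(a) There is a constant $c_0\in(0,1]$ with the following property. Let $\mathcal F$ be a set of slots and let $x_f\geq0$ satisfy $\sum_{f\in\mathcal F}(x_f+k)\leq c_0k^{N+1}$. Then there is a nonzero $Q\in\cP_k$, depending on the channel only through $(t(f))_{f\in\mathcal F}$, with $v_f(Q)\geq x_f$ for all $f\in\mathcal F$.

(b) Every fixed nonzero $Q\in\cP_k$ satisfies $\bE\,e^{v_f(Q)/k}\leq\kappa$.
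\end{lemma}

\begin{lemma}\label{lem:dense}
There is a constant $C_1$ such that, if $L\leq k^{N+1}$, the following holds with probability at least $1-Ce^{-ck}$. For every slot $f$ and every $z\in\bC$ with $|z|\leq b$, some $Q\in\cP_{C_1k}$ satisfies $|Q(f)-z|\leq\exp(-k^{N+1})$.
\end{lemma}

\begin{lemma}\label{lem:product}
There are constants $\epsilon_0\in(0,1)$ and $C_2$ such that, if $L\leq\epsilon_0k^N$, the following holds with probability at least $1-Ce^{-ck}$. For every $i$ and all $P,P'\in\cP_k$, not both zero,
\[
\prod_{f=1}^L|\theta_i(f)P(f)+P'(f)|\geq\exp(-C_2k^{N+1}).
\]
\end{lemma}

\section{Sum Capacity of the $K$ User Interference Channel with $L$ Frequency Slots}
Our main result is the following.

\begin{theorem}\label{thm:main}
There are positive constants $c,C,\Gamma_0$ such that for all $L\geq1$ and $\rho\geq e$,
\begin{equation}\label{eq:main}
c\Gamma-C\ \leq\ \bE\,\Delta_L(\rho)\ \leq\ C(\Gamma+1).
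\end{equation}
Moreover $\Delta_L(\rho)\geq-C$ always, and if $\Gamma\geq\Gamma_0$ then
\begin{equation}\label{eq:prob}
\Pr\big(c\Gamma\leq\Delta_L(\rho)\leq C\Gamma\big)\geq1-Ce^{-c\Gamma}-Ce^{-cS/\Gamma}.
\end{equation}
\end{theorem}

Both bounds use polynomials in $\cP_{\cO(k)}$ with $k^{N+1}$ of order $LS$. By (\ref{eq:count}), this is the size at which there are enough polynomials to fill $L$ slots down to the noise level. The loss in rate will be of order $S/k$, which is of order $\Gamma$. We first treat the normalized channel with $\Gamma$ large, and finish the proof in Section \ref{sec:finish}.

\subsection{Converse Proof for Theorem \ref{thm:main}}\label{sec:conv}
For random vectors in $\bC^n$ put $\sh(\cdot)=h(\cdot)/n-\log(\pi e)$ and $\sI=I/n$, where $h$ is differential entropy and $I$ is mutual information. A standard complex Gaussian vector has $\sh=0$. Adding an independent summand does not decrease $\sh$. For independent $A,B,D$ we also have the standard inequalities \cite{KM}
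\begin{align}
\sh(A+B+D)+\sh(B)&\leq\sh(A+B)+\sh(B+D),\label{eq:sub}\\
\sh(A-D)+\sh(B)&\leq\sh(A-B)+\sh(B-D).\label{eq:tri}
\end{align}
In any dimension they follow from $I(A;A+B+D)\leq I(A;A+B)$ and $I(A;A-D)\leq I(A;A-B,B-D)$. Iterating (\ref{eq:sub}) gives, for independent summands,
\begin{equation}\label{eq:many}
\sh\Big(B+\sum_lA_l\Big)-\sh(B)\leq\sum_l\big(\sh(B+A_l)-\sh(B)\big).
\end{equation}
A member of $\cP_k$ may have on the order of $k^N$ monomials, and (\ref{eq:many}) pays for each one separately. The next lemma, proved in Appendix \ref{app:dilate}, avoids this cost.

\begin{lemma}\label{lem:dilate}
Let $U$ be a random vector in $\bC^n$ with finite second moment and finite differential entropy. Let $t_1,\dots,t_N$ be commuting invertible matrices and let $W$ be the list $(1,1,-1,t_1,\dots,t_N)$. Suppose that $\epsilon>0$ and
\[
\sh\Big(\sum_{w\in W}wU_w\Big)\leq\sh(U)+\epsilon,
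\]
with one independent copy $U_w$ of $U$ for each entry of $W$. Then for all $p,q\in\cP_k$ and independent copies $U',U''$ of $U$,
\[
\sh\big(p(t)U+q(t)U'+U''\big)\leq\sh(U)+100k\epsilon .
\]
\end{lemma}

\emph{Step 1: A good code must align.}
Let $(R_1,\dots,R_K)$ be achievable. Take a code over $n$ time and frequency slots in total, long enough that the error terms in Fano's inequality are at most $1$ per slot. Let $U_j$ be the codeword $X_j$ plus an independent standard Gaussian vector, and put $B_i=\sum_{j\neq i}g_{ij}U_j$.

Changing the variances of an independent Gaussian summand $G$ by bounded factors changes $\sh(V+G)$ by $\cO(1)$. Indeed, $h(V+G)$ increases with the variances while $h(V+G)-h(G)$ decreases. Fano's inequality and the power constraint therefore give, for $j\neq i$,
\begin{equation}\label{eq:fano}
\begin{aligned}
R_i&\leq\sh(\theta_iU_i+B_i)-\sh(B_i)+\cO(1),&\qquad \sh(\theta_iU_i+B_i)&\leq S+\cO(1),\\
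R_j&\leq\sh(U_j)+\cO(1),& \sh(U_j)&\leq\sh(B_i)+\cO(1).
\end{aligned}
\end{equation}
Thus $R_i+R_j\leq S+\cO(1)$, which proves $\Delta_L\geq-C$.

Put $\delta=\max(1,KS/2-\sum_iR_i)$. The numbers $S-R_i-R_j$, $i<j$, are at least $-\cO(1)$ and sum to at most $(K-1)\delta$. So each is $\cO(\delta)$. Since $K\geq3$, every $R_i$ equals $S/2+\cO(\delta)$. By (\ref{eq:fano}) the same is true of every $\sh(U_j)$ and every $\sh(B_i)$.

Write $A\sim B$ if $\sh(A)$, $\sh(B)$ and the value of $\sh$ on the sum of independent copies of $A$ and $B$ all equal $S/2+\cO(\delta)$. By (\ref{eq:sub}) this relation is transitive, at the price of a larger constant. It is also preserved when both sides are multiplied by some $g_{ij}$. We use these facts a bounded number of times. The estimate for $\sh(B_i)$ gives $g_{ij}U_j\sim g_{il}U_l$ for distinct $i,j,l$. Receiver 1 thus gives $U_j\sim U_l$ for distinct $j,l\geq2$, and receiver 2 gives $U_1\sim U_3$. With $U=U_1$ we obtain $U\sim U_j$ for all $j$, including $j=1$. For distinct $i,j\geq2$, receiver $i$ gives $U\sim g_{ij}U_j\sim g_{ij}U$. Hence $U\sim t_\nu U$ for all $\nu$. Finally, (\ref{eq:tri}) with $B$ a copy of $-U$ gives $U\sim-U$. By (\ref{eq:many}),
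\begin{equation}\label{eq:align}
\sh(U)=S/2+\cO(\delta),\qquad \sh\Big(\sum_{w\in W}wU_w\Big)\leq\sh(U)+\cO(\delta).
\end{equation}
The direct link behaves in the opposite way. By (\ref{eq:fano}), $\sh(\theta_1U+B_1)\geq S-\cO(\delta)$. Add an independent copy $U'$ of $U$ and apply (\ref{eq:many}) with $B=U'$ to get
\begin{equation}\label{eq:direct}
\sh(\theta_1U+U')\geq S-\cO(\delta).
\end{equation}

\emph{Step 2: Approximating the direct link.}
Let $k=\lceil(4LS/c_0)^{1/(N+1)}\rceil$. Then $k/S=\cO(1/\Gamma)$, which is as small as we wish when $\Gamma$ is large. By Lemma \ref{lem:basic}(a), for each $f$ there is a nonzero $E_f\in\cP_k$, independent of $t(f)$, with $v_{f'}(E_f)\geq3S$ for all $f'\neq f$. Put
\[
a(f)=E_f(f),\qquad \bar v=\frac1L\sum_fv_f(E_f).
\]
Convexity and Lemma \ref{lem:basic}(b) give $\bE e^{\bar v/k}\leq\kappa$. So $\bar v\leq S/8$ except with probability $\kappa e^{-S/(8k)}$. Assume this and the conclusion of Lemma \ref{lem:dense}. Neither event depends on the code.

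Choose $Q_f\in\cP_{C_1k}$ with $|Q_f(f)-\theta_1(f)|\leq e^{-3S}$. The polynomials $p=\sum_fE_fQ_f$ and $q=\sum_fE_f$ lie in $\cP_{Ck}$, since $L\leq k^{N+1}$. In every slot,
\[
|p(f)-a(f)\theta_1(f)|+|q(f)-a(f)|\leq e^{Ck-3S}\leq e^{-S}.
\]
Therefore $a(\theta_1U+U')=V_0+V_1$, where $V_0=p(t)U+q(t)U'$ and $\bE\|V_1\|^2=\cO(n)$.

\emph{Step 3: Comparing the two estimates.}
Let $G,G'$ be independent standard Gaussian vectors. Observing the pair $(V_0+G,V_1+G')$ is at least as informative about $(V_0,V_1)$ as observing its sum. Hence
\[
\sh(V_0+V_1)\leq\sh(V_0+V_1+G+G')\leq\log2+\sh(V_0+G)+\sh(V_1+G')\leq\sh(V_0+U'')+\cO(1).
\]
The last step uses the fact that $U''$ contains an independent standard Gaussian summand. By Lemma \ref{lem:dilate} and (\ref{eq:align}), the right side is at most $S/2+\cO(k\delta)$. By (\ref{eq:direct}), the left side is
\[
\sh(\theta_1U+U')-2\bar v\geq3S/4-\cO(\delta).
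\]
So $\delta\geq cS/k$. For $\Gamma$ large this forces $\delta>1$, and we conclude that
\begin{equation}\label{eq:lower}
\Pr(\Delta_L\geq c\Gamma)\geq1-Ce^{-c\Gamma}-Ce^{-cS/\Gamma}.
\end{equation}

\subsection{Achievability Proof for Theorem \ref{thm:main}}
Let $k$ be large, let $L\leq\epsilon_0k^N$, and assume the conclusion of Lemma \ref{lem:product}. The value of $k$ is fixed in Step 3, and the constants in Steps 1 and 2 do not depend on that choice. Let $\sigma$ be an integer constant with $2^\sigma\geq Kb$. For $x\in\bZ^L$ write $\langle x\rangle=\sum_fx_f$, and let $x-\sigma$ have entries $x_f-\sigma$.

\emph{Step 1: The constellation.}
We need a set of polynomials that grows little when interference is added, and whose values do not cluster at any scale. One maximization gives both properties. For $u\in\bZ^L$ put
\[
\cA(s,u)=\{P\in\cP_s:\ |P(f)|\leq e^{-u_f}\text{ for all }f\}.
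\]
Let $s_0=\lceil k/2\rceil$. Call $(s,u)$ admissible if $s$ is an integer in $[s_0,k]$ and $\cA(s,u)\neq\{0\}$. By Lemma \ref{lem:product}, admissible pairs have $\langle u\rangle\leq C_2k^{N+1}$. By (\ref{eq:count}) we may choose a constant $\gamma>0$ such that
\[
\gamma\big(L\lceil\beta k\rceil+C_2k^{N+1}\big)\leq\tfrac12\log|\cP_{s_0}| .
\]
Put $\lambda=(4/k)\log|\cP_k|=\cO(k^N)$, and fix an admissible pair that maximizes
\[
\Psi(s,u)=\log|\cA(s,u)|+\gamma\langle u\rangle-\lambda(s-s_0).
\]
A maximizer exists because the values of $\Psi$ are bounded above and only finitely many lie in any bounded interval. Write $\cA=\cA(s,u)$ and $\ell=\log|\cA|$.

The pair with first entry $s_0$ and all $u_f=-\lceil\beta k\rceil$ gives the whole of $\cP_{s_0}$. Comparison with it shows that $\Psi(s,u)\geq0$ and $\ell-\lambda(s-s_0)\geq\frac12\log|\cP_{s_0}|$. In particular $s-s_0\leq k/4$. Since $k$ is large,
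\begin{equation}\label{eq:size}
s+\sigma\leq k,\qquad ck^{N+1}\leq\ell\leq Ck^{N+1},\qquad\langle u\rangle\geq-Ck^{N+1}.
\end{equation}
Comparison with $(s+\sigma,u+x-\sigma)$ gives, for every $x\in\bZ^L$,
\begin{equation}\label{eq:reg}
|\cA(s+\sigma,u+x-\sigma)|\leq\max\big\{1,\ \exp(\ell+Ck^N-\gamma\langle x\rangle)\big\}.
\end{equation}

\emph{Step 2: Distances at a receiver.}
Fix $i$. Let $P_1,\dots,P_4$ be independent and uniform on $\cA$, and put
\[
D(f)=e^{u_f}\big[\theta_i(f)(P_1-P_2)(f)+(P_3-P_4)(f)\big].
\]
Call the quadruple trivial if $P_1=P_2$ and $P_3=P_4$. This has probability $e^{-2\ell}$. For a nontrivial quadruple define
\[
\Xi=\sum_f\big(-\log|D(f)|\big)^+ .
\]
Lemma \ref{lem:product}, (\ref{eq:size}) and $|D(f)|\leq2b+2$ show that $\Xi\leq M$ for some fixed $M=\cO(k^{N+1})$. For a trivial quadruple define $\Xi=M+Lk$. In all cases $\Xi\leq C_3\ell$ for a constant $C_3$. With $\eta=\frac12\min(\gamma,1/C_3)$ we claim that
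\begin{equation}\label{eq:moment}
\bE\,e^{\eta\Xi}\leq\exp(Ck^N).
\end{equation}
Trivial quadruples contribute at most $e^{-2\ell+\ell/2}\leq1$. To a nontrivial quadruple attach the vector $x$ with entries $x_f=\lfloor(-\log|D(f)|)^+\rfloor$, so that $\langle x\rangle\leq\Xi\leq\langle x\rangle+L$. Fix $P_2,P_3,P_4$. Two choices of $P_1$ with the same $x$ differ in slot $f$ by at most $2be^{-u_f-x_f}$; when $x_f=0$ this holds because both lie in $\cA$. Their difference thus belongs to the set in (\ref{eq:reg}). So any $x$ that occurs has probability at most
\[
\max\big\{e^{-\ell},\ \exp(Ck^N-\gamma\langle x\rangle)\big\}\leq\exp(Ck^N-2\eta\langle x\rangle).
\]
Summing over $x\geq0$ bounds the nontrivial contribution by $e^{Ck^N+\eta L}(1-e^{-\eta})^{-L}$. This proves (\ref{eq:moment}).

\emph{Step 3: The coding scheme.}
Set
\[
k=\big\lfloor(c_1LS)^{1/(N+1)}\big\rfloor,\qquad B=\Big\lfloor\frac{kLS}{2\ell}\Big\rfloor,
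\]
where the constant $c_1$ is small enough that (\ref{eq:size}) guarantees $B\geq2k/\eta$. Then $B=\cO(k)$, and $k^N/L$ is of order $\Gamma$. When $\Gamma$ is large, $k$ is large, $L\leq\epsilon_0k^N$, and $B\leq e^k$.

A supersymbol consists of $k$ time slots in each of the $L$ frequency slots. Transmitter $j$ draws $P_{j1},\dots,P_{jB}$ independently and uniformly from $\cA$ and sends
\[
X_j(f,\tau)=\sqrt{\frac{\rho}{KB}}\ \sum_{m=1}^B\omega_m(f,\tau)\,e^{u_f}P_{jm}(f).
\]
The gains $\omega_m(f,\tau)$ are i.i.d.\ $\mathcal{CN}(0,1)$ and are the same for all users. They form a time sharing variable known to all nodes. Each user has average power at most $\rho/K$. Random coding over supersymbols, with interference treated as noise, achieves the rates $R_i=I(X_i;Y_i|\omega)/(kL)$.

Regard each $g_{ij}$ as one of the polynomials $1,T_1,\dots,T_N$. Given $\omega$, the interference at receiver $i$ is determined by the $B$ polynomials $\sum_{j\neq i}g_{ij}P_{jm}$. These lie in $\cA(s+\sigma,u-\sigma)$. By (\ref{eq:reg}) with $x=0$,
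\begin{equation}\label{eq:int}
h(Y_i|X_i,\omega)\leq B\ell+\cO(k^{N+1}).
\end{equation}
The noise entropy $kL\log(\pi e)$ is absorbed in the last term.

To bound $h(Y_i|\omega)$ from below, choose $j\neq i$ with $g_{ij}=1$ and put $V=\theta_iX_i+X_j$. Let $V'$ be a conditionally independent copy of $V$ given $\omega$. A density $\phi$ has entropy at least $-\log\int\phi^2$. Together with Jensen's inequality this gives
\begin{equation}\label{eq:renyi}
h(Y_i|\omega)\geq h(V+Z_i|\omega)\geq kL\log(2\pi)-\log\bE\,e^{-\|V-V'\|^2/2}.
\end{equation}
The difference $V-V'$ involves $B$ independent quadruples as in Step 2, with associated variables $D_m,\Xi_m$. Averaging over $\omega$ first,
\[
\bE\,e^{-\|V-V'\|^2/2}=\bE\prod_f\Big(1+\frac{\rho\,d_f}{2K}\Big)^{-k},\qquad d_f=\frac1B\sum_m|D_m(f)|^2 .
\]
All the quadruples are trivial with probability $e^{-2B\ell}$. Otherwise let $B'\geq1$ of them be nontrivial. Let $\bar\Xi'$ be the average of $\Xi_m$ over these, and $\bar\Xi$ the average over all $m$. The inequality of arithmetic and geometric means gives
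\[
\prod_fd_f^{-1}\leq(B/B')^Le^{2\bar\Xi'}\leq2^Le^{2\bar\Xi}.
\]
For the second inequality, if $B'\geq B/2$ we use $\bar\Xi\geq\bar\Xi'$. If $B'<B/2$ we use $\bar\Xi\geq\bar\Xi'+Lk/2$ and $B\leq e^k$. Since $2k/B\leq\eta$, independence, Jensen's inequality and (\ref{eq:moment}) give
\[
\bE\,e^{2k\bar\Xi}=\big(\bE\,e^{2k\Xi/B}\big)^B\leq\big(\bE\,e^{\eta\Xi}\big)^{2k/\eta}\leq\exp(Ck^{N+1}).
\]
Consequently
\[
\bE\,e^{-\|V-V'\|^2/2}\leq e^{-2B\ell}+(4K/\rho)^{kL}\exp(Ck^{N+1}).
\]
As $2B\ell\leq kLS$, (\ref{eq:renyi}) yields $h(Y_i|\omega)\geq2B\ell-\cO(k^{N+1})$. Subtracting (\ref{eq:int}),
\[
kLR_i\geq B\ell-\cO(k^{N+1})\geq kLS/2-\cO(k^{N+1}).
\]
Every user therefore achieves $S/2-\cO(\Gamma)$. For $\Gamma$ large we have shown that
\begin{equation}\label{eq:upper}
\Pr(\Delta_L\leq C\Gamma)\geq1-Ce^{-cS/\Gamma}.
\end{equation}

\subsection{Completing the Proof of Theorem \ref{thm:main}}\label{sec:finish}
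Undoing the normalization changes $S$ by $\cO(1)$. So $\Delta_L\geq-C$ holds for the original channel, and so do (\ref{eq:lower}) and (\ref{eq:upper}) when $\Gamma$ is at least a large constant $\Gamma_0$. This proves (\ref{eq:prob}). In this range (\ref{eq:main}) follows from (\ref{eq:lower}) and (\ref{eq:upper}), because $-C\leq\Delta_L\leq KS/2$ and $Se^{-cS/\Gamma}=\cO(1)$.

If $\Gamma<\Gamma_0$, the lower bound in (\ref{eq:main}) follows from $\Delta_L\geq-C$. For the upper bound put $L_0=\lfloor S^N/\Gamma_0^{N+1}\rfloor<L$. If $L_0=0$, then $S$ is bounded and there is nothing to prove. Otherwise divide the slots into groups of sizes between $L_0/3$ and $L_0$, and code separately over each group. The value of $\Gamma$ for each group lies in $[\Gamma_0,2\Gamma_0]$. Each group thus has expected gap $\cO(1)$, and the theorem follows.

\section{The $\cO(1)$ Capacity of the $K$ User Interference Channel}
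We first fix the number of slots. The case $L=1$ is the constant interference channel.

\begin{theorem}\label{thm:const}
Fix $K\geq3$ and $L\geq1$. For Lebesgue almost every choice of coefficients in $\bC^{K^2L}$,
\[
\sC_L(\rho)=\frac K2\log\rho-\Theta\Big((\log\rho)^{1-\frac1{(K-1)(K-2)}}\Big)\qquad\text{as }\rho\to\infty,
\]
where the implied positive constants may depend on $K$, $L$ and the coefficients. In particular the sum capacity is not of the form $(K/2)\log(1+\rho)+\cO(1)$.
\end{theorem}
\begin{IEEEproof}
Draw the coefficients uniformly from the annulus $1/m\leq|z|\leq m$, where $m\geq2$ is an integer. Both $\Gamma$ and $S/\Gamma$ grow as positive powers of $S$. So the failure probabilities in (\ref{eq:prob}) are summable over integer $S$, and the Borel--Cantelli lemma gives the claim along these values. Monotonicity of $\sC_L$ extends it to all large $\rho$, with an additional error of $\cO(1)$. Finally take the union over $m$.
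\end{IEEEproof}

The next theorem identifies the diversity at which the gap becomes bounded.

\begin{theorem}\label{thm:gap}
Let $L=L(\rho)$. The expected gap $\bE\,\Delta_L(\rho)$ stays bounded as $\rho\to\infty$ if and only if
\[
\liminf_{\rho\to\infty}\frac{L(\rho)}{(\log\rho)^N}>0 .
\]
With an infinite sequence of frequency slots, almost surely, for all $\rho\geq e$,
\[
\frac K2\log\rho-C\leq\liminf_{L\to\infty}\sC_L(\rho)\leq\sup_L\sC_L(\rho)\leq\frac K2\log\rho+C .
\]
\end{theorem}
\begin{IEEEproof}
The first statement and the last inequality follow directly from Theorem \ref{thm:main}. For the remaining bound let $S$ be an integer, and code separately over consecutive groups of $S^N$ slots. The capacities of the groups are i.i.d., with mean at least $KS/2-C$. Apply the strong law of large numbers for each integer $S$, and then monotonicity in $\rho$.
\end{IEEEproof}

\section{Degrees of Freedom of Vector Space Schemes with $L$ Frequency Slots}
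A vector space scheme over $n_0$ time slots consists of subspaces $V_1,\dots,V_K$ of $\bC^n$, $n=n_0L$, such that
\[
H^{[ii]}V_i\cap\sum_{j\neq i}H^{[ij]}V_j=\{0\}\qquad\text{for all }i .
\]
Let $d_{\rm lin}(L)$ be the supremum of $\sum_j\dim V_j/n$ over all $n_0$ and all such schemes.

\begin{theorem}\label{thm:lin}
There are positive constants $c,C$, depending only on $K$, such that almost surely
\[
cL^{-1/N}\leq\frac K2-d_{\rm lin}(L)\leq CL^{-1/N}.
\]
\end{theorem}
\begin{IEEEproof}
For every integer $m\geq1$, the scheme of \cite{CJ} almost surely gives each user at least $m^N$ dimensions in $(m+1)^N+m^N$ frequency slots. Taking the largest $m$ that fits in $L$ slots gives the upper bound. If no $m$ fits, the bound is trivial.

For the lower bound, normalize the channel and let $\delta=K/2-\sum_j\dim V_j/n$. Inequalities (\ref{eq:sub})--(\ref{eq:fano}) hold for subspaces, with $\dim/n$ in place of $\sh$, with $R_j=\dim V_j/n$ and $S=1$, and without the $\cO(1)$ terms. Write $V=V_1$ and $WV=V+\sum_\nu t_\nu V$. Step 1 of Section \ref{sec:conv} then gives $\delta\geq0$ and
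\begin{equation}\label{eq:lin}
\epsilon:=\dim WV-\dim V=\cO(\delta n),\qquad\dim(\theta_1V+V)-\dim V\geq n/2-\cO(\delta n).
\end{equation}
Choose a positive integer $r=\cO(L^{1/N})$ such that there are at least $L$ monomials of degree at most $r$. For each $f$, some nonzero complex polynomial of degree at most $r$ vanishes at $t(1),\dots,t(f-1)$, and almost surely it does not vanish at $t(f)$. So these monomials span all functions of $f$. In particular $\theta_1$ is a linear combination of them.

We now use the argument of \cite{Pet,Lec}. Put $\alpha=1+1/r$ and choose a subspace $V'\subset V$ minimizing $\dim WV'-\alpha\dim V'$. Comparison with $V$ gives $\dim WV'-\dim V'\leq\epsilon$ and $\dim V-\dim V'\leq r\epsilon$. For a subspace $A$ and a monomial $s$ in $t$, let $V''=V'\cap s^{-1}A$. Then $sWV''\subset WA$, so that
\[
\dim W(A+sV')-\dim WA\leq\dim WV'-\dim WV''\leq\alpha(\dim V'-\dim V'')=\alpha\big(\dim(A+sV')-\dim A\big).
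\]
Build $W^jV'$ from $V'$ by adding the spaces $sV'$ one at a time. With $D_j=\dim W^jV'-\dim V'$, the last display sums to $D_{j+1}\leq\epsilon+\alpha D_j$. Hence $D_r\leq3r\epsilon$. Since $\theta_1V'+V'\subset W^rV'$, we get $\dim(\theta_1V+V)-\dim V\leq4r\epsilon$. Now (\ref{eq:lin}) gives $\delta\geq c/r$.
\end{IEEEproof}

\section{Conclusion}
The sum capacity of the generic $K$ user interference channel falls short of $(K/2)\log\rho$ by an amount of order $((\log\rho)^N/L)^{1/(N+1)}$, up to an additive constant. Until this gap becomes bounded, the fraction of $(K/2)\log\rho$ that is lost has order $(L\log\rho)^{-1/(N+1)}$. Frequency slots and bits of signal resolution thus enter only through their product. The slow convergence of alignment schemes is a property of the channel, and no choice of code removes it. Our upper and lower constants do not match, and we have not tracked their dependence on $K$. It remains open whether the gap divided by $\Gamma$ has a limit as $\Gamma\to\infty$, and how the capacity behaves when $K$ grows together with $L$ and $\rho$.

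\appendices

\section{Proof of Lemma \ref{lem:dilate}}\label{app:dilate}
Consider auxiliary random vectors $\Omega$, jointly distributed with $U$, such that $I(U;\Omega)<\infty$. For a nonempty list $\cM$ of signed monomials in $t$, with repetitions allowed, define
\[
F_\Omega(\cM)=\sh\Big(\sum_{m\in\cM}mU_m\ \Big|\ (\Omega_m)_{m\in\cM}\Big),
\]
where each entry has its own independent copy $(U_m,\Omega_m)$ of $(U,\Omega)$. This quantity is finite, and it does not decrease when the list is enlarged. Let $W\cM$ be the list of all products of an entry of $W$ and an entry of $\cM$.

\emph{Step 1: Choosing the auxiliary variable.}
Put $r=3k+4$, $\alpha=1+1/r$ and $\zeta=\epsilon|W|^{-r}$. The functional
\[
\Phi(\Omega)=F_\Omega(W)-F_\Omega(1)+\tfrac1r\sI(U;\Omega)=F_\Omega(W)-\alpha F_\Omega(1)+\tfrac1r\sh(U)
\]
is nonnegative, and it is at most $\epsilon$ for constant $\Omega$. Fix $\Omega$ with $\Phi(\Omega)\leq\min(\epsilon,\inf\Phi+\zeta)$, and write $F=F_\Omega$. Then
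\begin{equation}\label{eq:aux}
F(W)-F(1)\leq\epsilon,\qquad\sI(U;\Omega)\leq r\epsilon .
\end{equation}

\emph{Step 2: Growth under multiplication by $W$.}
Let $\cM'$ be obtained from $\cM$ by appending one entry $s$. We claim that
\begin{equation}\label{eq:pet}
F(W\cM')-F(W\cM)\leq\alpha\big(F(\cM')-F(\cM)\big)+\zeta .
\end{equation}
Let $V=\sum_{m\in\cM}mU_m$, built from copies independent of $(U,\Omega)$. Put $\Lambda=(\Omega,(\Omega_m)_{m\in\cM})$ and $\Omega^*=(\Lambda,sU+V)$. Then
\[
F(1)-F_{\Omega^*}(1)=\sI(U;sU+V\mid\Lambda)=F(\cM')-F(\cM).
\]
In particular $I(U;\Omega^*)<\infty$. Take independent copies $(U_w,V_w,\Lambda_w)$ of $(U,V,\Lambda)$ for $w\in W$. Since $s$ commutes with every $w$, data processing gives
\begin{align*}
F(W\cM')-F(W\cM)&=\sI\Big(\sum_wwU_w\,;\ \sum_ww(sU_w+V_w)\ \Big|\ (\Lambda_w)_w\Big)\\
&\leq\sI\Big(\sum_wwU_w\,;\ (sU_w+V_w)_w\ \Big|\ (\Lambda_w)_w\Big)=F(W)-F_{\Omega^*}(W).
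\end{align*}
The inequality $\Phi(\Omega)\leq\Phi(\Omega^*)+\zeta$ bounds the last expression by $\alpha(F(1)-F_{\Omega^*}(1))+\zeta$. This proves (\ref{eq:pet}).

Let $D_j=F(W^j)-F(1)$. Build the list $W^j$ from the list $(1)$ one entry at a time and sum (\ref{eq:pet}). For $j<r$ this gives $D_{j+1}-D_1\leq\alpha D_j+\epsilon$. Since $D_1\leq\epsilon$ and $\alpha^r\leq3$,
\begin{equation}\label{eq:Dr}
D_r\leq6r\epsilon .
\end{equation}

\emph{Step 3: Passing to polynomials.}
Expanding each coefficient into units, write
\[
A:=p(t)U+q(t)U'=\sum_{l=1}^{l_0}m_lU^{(l)},\qquad l_0\leq M:=2^{k+1}.
\]
Here each $m_l$ is a signed monomial of degree at most $k$, and each $U^{(l)}$ is $U$ or $U'$. Let $V_l$ be $m_l$ times a sum of $M$ fresh copies of $U$, and put $V=U''+\sum_lV_l$. Give every copy of $U$ its own auxiliary variable, and let $\boldsymbol\Omega$ denote all of these.

A signed monomial of degree at most $k$ is a product of at most $k+1$ entries of $W$. Because $W$ contains $1$ twice, it occurs in $W^r$ at least $2^{r-k-1}\geq M^2+1$ times. So $V$ corresponds to a sublist of $W^r$, and
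\[
\sh(V|\boldsymbol\Omega)\leq F(1)+D_r .
\]
Let $\phi_j$ be the value of $F$ on the list of $j$ ones. By (\ref{eq:sub}), applied conditionally, the increments of $\phi_j$ are nonincreasing. Hence $\phi_{M+1}-\phi_M\leq(\phi_{M+1}-\phi_1)/M\leq D_r/M$. The vectors $m_lU^{(l)}+V_l$ are conditionally independent given $(U,U',\boldsymbol\Omega)$, and $A+V$ is their sum plus $U''$. Therefore
\[
\sh(A+V|\boldsymbol\Omega)-\sh(V|\boldsymbol\Omega)=\sI(U,U';A+V|\boldsymbol\Omega)\leq\sum_l\sI\big(U^{(l)};m_lU^{(l)}+V_l\,\big|\,\boldsymbol\Omega\big)=l_0(\phi_{M+1}-\phi_M)\leq D_r .
\]
It follows that $\sh(A+U''|\boldsymbol\Omega)\leq F(1)+2D_r$. The vector $A+U''$ involves only three copies of $U$, so removing the conditioning costs at most $3\sI(U;\Omega)$. Using $F(1)=\sh(U)-\sI(U;\Omega)$, (\ref{eq:aux}) and (\ref{eq:Dr}), we obtain
\[
\sh(A+U'')\leq\sh(U)+14r\epsilon\leq\sh(U)+100k\epsilon .
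\]

\section{Proofs of Lemmas \ref{lem:basic} and \ref{lem:dense}}\label{app:dense}
\begin{IEEEproof}[Proof of Lemma \ref{lem:basic}]
(a) The values of $\cP_{k-1}$ in slot $f$ can be covered by at most $(4e^{\beta k+x_f})^2$ squares of diameter $e^{-x_f}$. If $c_0$ is small, (\ref{eq:count}) shows that the product of these numbers over $f\in\mathcal F$ is less than $|\cP_{k-1}|$. Two distinct polynomials then fall in the same square for every $f\in\mathcal F$, and their difference has the required property. To make the choice definite, take the first suitable $Q$ in a fixed ordering of $\cP_k$.

(b) Fix $t_2(f),\dots,t_N(f)$ and factor $Q(f)=Q'(f)\prod_{l=1}^d(t_1(f)-\xi_l)$, where $Q'$ is the leading coefficient of $Q$ in $T_1$. By H\"older's inequality and (\ref{eq:kappa}), the expectation of $\prod_l|t_1(f)-\xi_l|^{-1/k}$ is at most $\kappa^{d/k}$. The polynomial $Q'$ is nonzero, has integer coefficients, and has degree at most $k-d$. Repeat with the remaining variables. The process ends with a nonzero integer.
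\end{IEEEproof}

The remaining proofs use the fact that differentiation rarely turns a very small value into a much larger one. For nonzero $Q\in\cP_s$ put
\[
J_f(Q)=\log\Big(1+\sum_{\nu=1}^N\frac{|\partial_\nu Q(f)|}{|Q(f)|}\Big).
\]
As a function of $T_\nu$, the ratio $\partial_\nu Q/Q$ is a sum of at most $s$ terms $1/(T_\nu-\xi)$. So (\ref{eq:kappa}) gives
\begin{equation}\label{eq:J}
\bE\,e^{J_f(Q)}\leq1+N\kappa s .
\end{equation}
Choose a monomial $T^\mu$ of maximal total degree $d$ in $Q$. Choose multi-indices $0=\mu_0,\mu_1,\dots,\mu_d=\mu$, each obtained from the previous one by raising one coordinate by $1$. We call the sequence $Q_l=\partial^{\mu_l}Q/\mu_l!$ a \emph{derivative chain} of $Q$. Its members are nonzero and lie in $\cP_{2s}$, since the binomial factors that arise are at most $2^s$. The last member is a nonzero integer. Thus in every slot
\begin{equation}\label{eq:chain}
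v_f(Q_l)-v_f(Q_{l+1})\leq J_f(Q_l),\qquad v_f(Q_d)\leq0 .
\end{equation}

\begin{IEEEproof}[Proof of Lemma \ref{lem:dense}]
Let $C_4$ be a large constant. By (\ref{eq:count}), (\ref{eq:J}), Markov's inequality and a union bound, except with probability $CLe^{-k}\leq Ce^{-k/2}$ we have
\[
J_f(Q)\leq C_4(s^{N+1}+k),\qquad|\mathrm{Im}\,t_1(f)|\geq e^{-k}
\]
for all $f$, all integers $s\geq1$ and all nonzero $Q\in\cP_s$. Assume this, fix $f$, and write $v=v_f$.

Let $y\geq C_5k$ and $s=\lfloor c_2y^{1/(N+1)}\rfloor$. Take the constant $c_2$ small and then $C_5$ large. This ensures that $C_4((2s)^{N+1}+k)\leq y/2$, and that Lemma \ref{lem:basic}(a) provides a nonzero $Q\in\cP_s$ with $v(Q)\geq c_3y$, for a constant $c_3\in(0,1/2]$. If $v(Q)>y$, replace $Q$ by the first member of its derivative chain with $v\leq y$. By (\ref{eq:chain}) that member has $v\geq y/2$. In either case we obtain $Q\in\cP_{2s}$ with $c_3y\leq v(Q)\leq y$.

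Now start from any $y\geq0$ and apply this repeatedly, replacing $y$ by $y-v(Q)$, until the remainder is below $C_5k$. The remainders decrease geometrically. The product $G_y$ of the chosen polynomials, with the empty product equal to $1$, therefore satisfies
\[
y-C_5k\leq v(G_y)\leq y,\qquad G_y\in\cP_{Cy^{1/(N+1)}} .
\]
In particular, for $0\leq j\leq k^N+\lceil\log(1+b)\rceil$ there is $F_j\in\cP_{Ck}$ with $jk\leq v(F_j)\leq(j+C_5)k$.

We approximate $z$ greedily, starting with residual $z$. At stage $j$, write the residual as $F_j(f)(x+x't_1(f))$ with $x,x'$ real. Round $x,x'$ to integers $m_j,m_j'$ and subtract $F_j(f)(m_j+m_j't_1(f))$. The new residual has magnitude at most $(1+b)e^{-jk}$. The bounds on the previous residual, on $v(F_j)$ and on $\mathrm{Im}\,t_1(f)$ give $|m_j|,|m_j'|\leq e^{Ck}$. So $\sum_jF_j\cdot(m_j+m_j'T_1)$ lies in $\cP_{C_1k}$ for a constant $C_1$, and its value is within $\exp(-k^{N+1})$ of $z$.
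\end{IEEEproof}

\section{Proof of Lemma \ref{lem:product}}\label{app:product}
If a polynomial had an extremely small product of values, its derivative chain would pass through many separate ranges of scales. Each range could be filled with many distinguishable polynomials, and together these would contradict (\ref{eq:count}). We first show how to fill one range. Note that $1\leq L\leq\epsilon_0k^N$ forces $k$ to be large when $\epsilon_0$ is small.

\begin{lemma}\label{lem:family}
There are constants $c_4,C_6$ such that, for all sufficiently small $\epsilon_0$ and $L\leq\epsilon_0k^N$, the following holds with probability at least $1-Ce^{-ck}$. For every $y\in[0,\infty)^L$ with $\sum_fy_f\geq k^{N+1}$ there is a set $\cQ\subset\cP_{C_6k}$ with $\log|\cQ|\geq c_4k^{N+1}$, such that any two distinct $Q,Q'\in\cQ$ satisfy $v_f(Q-Q')\leq y_f$ for some $f$ with $y_f>0$.
\end{lemma}
\begin{IEEEproof}
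Put $m=\lfloor c_0k^N/2\rfloor$. A \emph{pattern} is a vector of nonnegative integers $(n_1,\dots,n_L)$ with sum $m$. There are at most $e^{m/4}(1-e^{-1/4})^{-L}\leq e^{m/4}5^L$ patterns. Since $\sum_f\lfloor y_f/k\rfloor\geq k^N-L\geq m$, each $y$ in the statement satisfies $y_f\geq kn_f$ for all $f$, for some pattern. It suffices to treat $y_f=kn_f$.

Let $C_7=\beta C_1+N+1$ and fix a pattern. For small $\epsilon_0$, Lemma \ref{lem:basic}(a) gives for each $f$ a nonzero $E_f\in\cP_k$, determined by $t(1),\dots,t(f-1)$, with
\[
v_{f'}(E_f)\geq kn_{f'}+C_7k\qquad\text{for all }f'<f .
\]
Put $\xi_f=v_f(E_f)^+/k$. By Lemma \ref{lem:basic}(b), the conditional expectation of $e^{\xi_f}$ given the earlier slots is at most $1+\kappa$. So $\Pr(\sum_f\xi_f>m/2)\leq(1+\kappa)^Le^{-m/2}$. The probability that this occurs for some pattern is at most $(5+5\kappa)^Le^{-m/4}\leq e^{-m/8}$. Assume that it occurs for none, and that the conclusion of Lemma \ref{lem:dense} holds.

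Put $\varrho_f=e^{k\xi_f-kn_f}$, and note that $\exp(-k^{N+1})\leq\varrho_f/2$. Use Lemma \ref{lem:dense} in slot $f$ to approximate each multiple of $3\varrho_f$ in $[0,1]$. This gives a set $\cQ_f\subset\cP_{C_1k}$ of at least $1/(3\varrho_f)$ polynomials, whose values in slot $f$ are at least $2\varrho_f$ apart. If $n_f=0$ it has just one element.

Let $\cQ$ consist of the sums $\sum_fE_fQ_f$ with $Q_f\in\cQ_f$. These lie in $\cP_{C_6k}$ with $C_6=1+C_1+N$. Consider two different choices, and let $f$ be the first index at which they differ. Then $n_f>0$. In slot $f$, the term with index $f$ in the difference has magnitude at least $2e^{-kn_f}$. The later terms total at most $2Le^{\beta C_1k}e^{-kn_f-C_7k}\leq e^{-kn_f}$. So the difference has $v_f\leq kn_f$, as required. In particular the sums are distinct, and
\[
\log|\cQ|\geq k\sum_f(n_f-\xi_f)-L\log3\geq km/2-L\log3\geq c_4k^{N+1}
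\]
with $c_4=c_0/8$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:product}]
The slots are independent, so (\ref{eq:J}) gives $\bE\exp(\sum_fJ_f(Q))\leq(1+2N\kappa k)^L$ for nonzero $Q\in\cP_{2k}$. By (\ref{eq:count}) and a union bound there is a constant $C_8$ such that, except with probability $e^{-k}$,
\begin{equation}\label{eq:Jsum}
\sum_fJ_f(Q)\leq C_8k^{N+1}\qquad\text{for all nonzero }Q\in\cP_{2k}.
\end{equation}
Assume this and the conclusion of Lemma \ref{lem:family}. Put $C_9=\beta C_6+2$. By (\ref{eq:count}), fix an integer constant $r$ such that
\begin{equation}\label{eq:r}
rc_4k^{N+1}>\log|\cP_{(C_6+3)k}|\qquad\text{for all }k .
\end{equation}
Take $\epsilon_0$ small enough that $C_9L\leq k^N$ and $r\leq2^k$. We claim that every nonzero $P\in\cP_k$ satisfies
\begin{equation}\label{eq:claim}
\sum_fv_f(P)^+\leq r(2+C_8)k^{N+1}.
\end{equation}

Suppose that $P$ violates (\ref{eq:claim}). We select members $F_0=P,F_1,\dots,F_r$ of its derivative chain. Given $F_0,\dots,F_{j-1}$, define
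\[
w^{(j)}_f=\min_{l<j}v_f(F_l),\qquad\psi_j(Q)=\sum_f\big(w^{(j)}_f-v_f(Q)\big)^+ .
\]
Along the chain, $\psi_j$ starts at $0$ and ends at a value at least $\sum_f(w_f^{(j)})^+$. By (\ref{eq:chain}) and (\ref{eq:Jsum}), it increases by at most $C_8k^{N+1}$ at each step. So if $\sum_f(w_f^{(j)})^+\geq2k^{N+1}$, we can choose $F_j$ with
\[
2k^{N+1}\leq\psi_j(F_j)\leq(2+C_8)k^{N+1}.
\]
Passing from $w^{(j)}$ to $w^{(j+1)}$ lowers the sum of positive parts by at most $\psi_j(F_j)$. Since (\ref{eq:claim}) fails, the selection can continue through $j=r$.

For $1\leq j\leq r$ put $y_f^{(j)}=(w_f^{(j)}-v_f(F_j)-C_9k)^+$. Its sum over $f$ is at least $2k^{N+1}-C_9Lk\geq k^{N+1}$. Let $\cQ^{(j)}$ be the corresponding set from Lemma \ref{lem:family}, and consider the sums
\[
\sum_{j=1}^rQ_jF_j\in\cP_{(C_6+3)k},\qquad Q_j\in\cQ^{(j)} .
\]
Take two different choices $(Q_j)$ and $(Q_j')$, and let $j$ be the last index at which they differ. In some slot $f$ we have $y_f^{(j)}>0$ and $v_f(Q_j-Q_j')\leq y_f^{(j)}$. In that slot $(Q_j-Q_j')F_j$ has magnitude at least $\exp(C_9k-w_f^{(j)})$. The earlier terms of the difference total at most $2r\exp(\beta C_6k-w_f^{(j)})$, which is smaller. So all the sums are distinct. There are at least $\exp(rc_4k^{N+1})$ of them, contradicting (\ref{eq:r}). This proves (\ref{eq:claim}).

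It remains to include the direct coefficients. If $P=0$, apply (\ref{eq:claim}) to $P'$. If $P\neq0$, condition on all the $t(f)$. By independence and (\ref{eq:kappa}),
\[
\bE\prod_f\big|\theta_i(f)+P'(f)/P(f)\big|^{-1}\leq\kappa^L .
\]
A union bound over $i,P,P'$ shows that, except with probability $e^{-k}$, all these products are at most $\exp(Ck^{N+1})$. Combining this with (\ref{eq:claim}) for $P$ proves the lemma.
\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{CJ} V.~R. Cadambe and S.~A. Jafar, ``Interference alignment and spatial degrees of freedom for the $K$ user interference channel,'' arXiv:0707.0323, 2007. Journal version: \emph{IEEE Trans. Inf. Theory}, vol.~54, no.~8, 2008.
\bibitem{HMN} A.~H{\o}st-Madsen and A.~Nosratinia, ``The multiplexing gain of wireless networks,'' in \emph{Proc. IEEE ISIT}, 2005.
\bibitem{EO} R.~Etkin and E.~Ordentlich, ``On the degrees-of-freedom of the $K$-user Gaussian interference channel,'' arXiv:0901.1695, 2009.
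\bibitem{MGMK} A.~S. Motahari, S.~Oveis-Gharan, M.~A. Maddah-Ali, and A.~K. Khandani, ``Real interference alignment: Exploiting the potential of single antenna systems,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~8, 2014.
\bibitem{MA} M.~A. Maddah-Ali, ``On the degrees of freedom of the compound MISO broadcast channels with finite states,'' in \emph{Proc. IEEE ISIT}, 2010.
\bibitem{WSV} Y.~Wu, S.~Shamai, and S.~Verd\'u, ``Information dimension and the degrees of freedom of the interference channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, no.~1, 2015.
\bibitem{SB} D.~Stotz and H.~B\"olcskei, ``Characterizing degrees of freedom through additive combinatorics,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~11, 2016.
\bibitem{NM} U.~Niesen and M.~A. Maddah-Ali, ``Interference alignment: From degrees-of-freedom to constant-gap capacity approximations,'' arXiv:1112.4879, 2011.
\bibitem{OEN} O.~Ordentlich, U.~Erez, and B.~Nazer, ``The approximate sum capacity of the symmetric Gaussian $K$-user interference channel,'' arXiv:1206.0197, 2012.
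\bibitem{NGJV} B.~Nazer, M.~Gastpar, S.~A. Jafar, and S.~Vishwanath, ``Ergodic interference alignment,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~10, 2012.
\bibitem{JWG} S.-W. Jeon, C.-Y. Wang, and M.~Gastpar, ``Approximate ergodic capacity of a class of fading 2-user 2-hop networks,'' arXiv:1210.2182, 2012.
\bibitem{BT} G.~Bresler and D.~N.~C. Tse, ``3 user interference channel: Degrees of freedom as a function of channel diversity,'' in \emph{Proc. Allerton Conf.}, 2009.
\bibitem{LO} C.~T. Li and A.~\"Ozg\"ur, ``Channel diversity needed for vector space interference alignment,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~4, 2016.
\bibitem{Pet} G.~Petridis, ``New proofs of Pl\"unnecke-type estimates for product sets in groups,'' \emph{Combinatorica}, vol.~32, 2012.
\bibitem{Lec} C.~Lecouvey, ``Pl\"unnecke and Kneser type theorems for dimension estimates,'' \emph{Combinatorica}, vol.~34, 2014.
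\bibitem{GGMT} W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, ``On a conjecture of Marton,'' \emph{Ann. of Math.}, vol.~201, 2025.
\bibitem{Bukh} B.~Bukh, ``Sums of dilates,'' \emph{Combin. Probab. Comput.}, vol.~17, 2008.
\bibitem{KM} I.~Kontoyiannis and M.~Madiman, ``Sumset and inverse sumset inequalities for differential entropy and mutual information,'' arXiv:1206.0489, 2012.
\bibitem{NNZ} C.~Nair, A.~Namayandeh, and Z.~Zhu, ``From an entropic inequality for sums in abelian groups to the theorems of Ruzsa and Pl\"unnecke,'' arXiv:2610.11614, 2026.
\bibitem{CL} D.~Conlon and J.~Lim, ``Sums of transcendental dilates,'' \emph{Bull. London Math. Soc.}, vol.~55, 2023.
\bibitem{Kau} R.~Kaufman, ``On Hausdorff dimension of projections,'' \emph{Mathematika}, vol.~15, 1968.
\bibitem{Amo} F.~Amoroso, ``Polynomials with high multiplicity,'' \emph{Acta Arith.}, vol.~56, pp.~345--364, 1990.
\bibitem{Mik} S.~V. Mikhailov, ``Transcendence type for almost all points of the $m$-dimensional complex space,'' \emph{Russian Math. Surveys}, vol.~63, no.~2, pp.~375--377, 2008.
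\end{thebibliography}
\end{document}
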